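\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\W}{\mathcal W}
\newcommand{\bS}{\mathbf S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tA}{\widetilde A}

\begin{document}
\title{Formal generators of Fukaya categories of orbifold surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
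We classify all formal generators of the partially wrapped Fukaya category of a graded orbifold surface with stops. Up to autoequivalence, they come from dissections into tagged arcs satisfying three local conditions. This determines the graded algebras derived equivalent to a graded skew-gentle algebra.

For smooth surfaces we obtain the folklore conjecture that graded gentle algebras are closed under derived equivalence. For orbifold surfaces we show that the corresponding conjecture of Barmeier, Schroll and Wang fails, already for ungraded algebras of type $\widetilde{\mathrm D}_5$. Our classification is its corrected form.
\end{abstract}
\maketitle

\section*{Introduction}

Barmeier, Schroll and Wang \cite{BSW} associate a partially wrapped Fukaya category $\W(\bS)$ to a graded orbifold surface with stops $\bS=(S,\Sigma,\eta)$. They identify it with the perfect derived category of a graded skew-gentle algebra $A$ and study which dissections of $\bS$ give formal generators. They conjecture that their \emph{formal dissections} account for every graded algebra derived equivalent to $A$ \cite[Conjecture 8.11]{BSW}. For the smooth surfaces of Haiden, Katzarkov and Kontsevich \cite{HKK}, this is the folklore conjecture that graded gentle algebras are closed under derived equivalence \cite[Conjecture 8.12]{BSW}. Both statements appear as conjectures in the recent survey \cite{BW}. In this paper we settle them by classifying all formal generators of $\W(\bS)$.

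For ungraded gentle algebras, closure under derived equivalence is a theorem of Schr\"oer and Zimmermann \cite{SZ}, reproved geometrically by Opper \cite{Op1}. In the graded case, \cite{JSW,Op2} decide when two given gentle algebras are derived equivalent. Tagged arcs on orbifold surfaces were studied by Cho and Kim \cite{CK}, Qiu, Zhang and Zhou \cite{QZZ}, and Amiot and Plamondon \cite{AP}. The last paper is the closest to ours. It classifies indecomposable objects, computes morphisms between tagged arcs, describes tilting objects by local conditions on dissections, and gives a complete list in type $\mathrm D$. Our Section~\ref{sec:cover} is a variant of that material. We claim no novelty for it, nor for the individual local configurations. What is new is that the list is complete for every surface and every grading.

A formal generator may have self-extensions, and its summands may be closed curves, so the rigidity arguments used for tilting objects do not apply. We use the derivation $f\mapsto |f|f$ instead. On a formal generator it defines a Hochschild class, as in Seidel's formality criterion \cite{AS}. We transfer this class to covers of $S$ and show that, on the universal cover of the underlying topological surface, all morphisms can be shifted into degree zero. The classification then follows by counting angles.

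\section{Main results}

\subsection{Classification of formal generators}

We consider systems of arcs which meet only at their ends, together with a tangent direction at each orbifold point, its \emph{orbifold stop}. An arc tangent to an orbifold stop is \emph{doubled}, and is used with both tags there. Such a system $\Delta$ is a \emph{pure dissection} if each complementary region contains one stop, each doubled arc has a free end, and the regions containing orbifold stops lift to triangles; see Definition~\ref{def:pure} for the precise conditions. Let $T_\Delta$ be the sum of its tagged arcs and put $B_\Delta=\End^\bullet(T_\Delta)$.

We call the disk with two orbifold points and one stop \emph{exceptional}. Its Fukaya category is also that of a smooth annulus with two stops on each boundary component \cite[\S8.4]{BSW}, so excluding it loses nothing.

\begin{theorem}\label{main}
Let $\bS$ be a graded orbifold surface with stops which is not exceptional. An object $T\in\W(\bS)$ is a formal generator if and only if
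\[
\add T=\add F(T_\Delta)
\]
for a pure dissection $\Delta$ and an autoequivalence $F$ of the DG category $\W(\bS)$. One can take $F=\mathrm{id}$ unless some boundary component has exactly one stop and winding number zero.
\end{theorem}

The autoequivalence is needed. For the annulus with $\W(\bS)\simeq\mathrm D^{\mathrm b}(\mathbb P^1)$, the object $\mathcal O\oplus\mathcal O_p$ is a formal generator for every rational point $p$, but $\mathcal O_p$ is a closed curve unless $p=0,\infty$.

\subsection{Derived equivalences of graded algebras}

\begin{theorem}\label{algebras}
Let $A$ be a graded skew-gentle algebra whose surface $\bS$ is not exceptional, and let $B$ be any graded algebra. There is a triangle equivalence $\per B\simeq\per A$ if and only if $B$ is graded Morita equivalent to $B_\Delta$ for a pure dissection $\Delta$ of $\bS$. If $B$ is moreover finite-dimensional and basic, then $B\simeq B_\Delta$ for suitable gradings of the arcs.
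\end{theorem}

\begin{corollary}\label{gentle}
Let $A$ be a connected graded gentle algebra over any field which is finite-dimensional or homologically smooth. Every graded algebra $B$ with $\per B\simeq\per A$ is graded Morita equivalent to a graded gentle algebra.
\end{corollary}

\subsection{A counterexample}

Let $B_n$ be the ungraded algebra with quiver
\[
a\xrightarrow{\;u\;}0\xrightarrow{w_1}1\xrightarrow{w_2}\cdots\xrightarrow{w_n}n\xrightarrow{\;t\;}b,
\qquad 0\xrightarrow{\;v\;}n,
\]
and relations $vu=0$ and $tv=tw_n\cdots w_1$.

\begin{theorem}\label{counter}
Let $n\ge3$ and let $\bS$ be the disk with two orbifold points and $n$ stops. Then $\per B_n\simeq\W(\bS)$, but $B_n$ is not graded Morita equivalent to $\mathrm H^\bullet(\mathbf A_\Delta)$ for any formal dissection $\Delta$ of $\bS$ in the sense of \cite{BSW}. Hence \cite[Conjecture 8.11]{BSW} is false.
\end{theorem}

\subsection{Structure of the paper}

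Section~\ref{sec:cover} describes objects and morphisms on the universal cover. Section~\ref{sec:der} reduces formality to a condition on degrees, and Section~\ref{sec:diss} solves this condition, proving Theorem~\ref{main}. Section~\ref{sec:equiv} deduces Theorem~\ref{algebras} and Corollary~\ref{gentle}. Section~\ref{sec:counter} proves Theorem~\ref{counter}.

\begin{notation}
We work over a field $\Bbbk$, of characteristic $\ne2$ if $S$ has orbifold points. Surfaces are connected and, as in \cite{BSW}, have at least one boundary stop. This is also our standing assumption on the surface of a skew-gentle algebra. Full boundary stops and boundary components without stops are allowed. Graded algebras are DG algebras with zero differential. We write $\add T$ for the closure of $T$ under shifts, finite sums and summands. A \emph{generator} is a split-generator. It is \emph{formal} if its DG endomorphism algebra is formal, which depends only on $\add T$. \emph{Basic} means that the indecomposable summands of the free module are pairwise nonisomorphic even up to shift.
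\end{notation}

\section{Curves on the universal cover}\label{sec:cover}

\subsection{Standard dissections and covers}

A \emph{standard dissection} $\Delta_0$ joins each orbifold point to the boundary by exactly one arc. It cuts $S$ into disks containing one boundary stop and annuli containing one full stop. It defines a graded skew-gentle algebra $A$, and $\per A\simeq\W(\bS)$ as DG categories for every choice of $\Delta_0$ \cite[Theorems 7.12, 7.13, 8.9]{BSW}.

Write the interior of $S$ as $\mathbb H/\Gamma$, where $\mathbb H$ is the hyperbolic plane, with cusps at the boundary components without stops and funnels at the others. Represent each interval of $\partial S\smallsetminus\Sigma$ by a point at infinity. The lifts of these points and the parabolic fixed points are the \emph{marked points}. The stops lift to open intervals at infinity, which we also call stops. The fixed points in $\mathbb H$ of involutions of $\Gamma$ are the \emph{orbifold points}. A geodesic through such a point is invariant under its involution.

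The arcs of $\Delta_0$ lift to complete geodesics. These are the edges of a tree $\mathcal T$ whose vertices are the marked points, and each complementary region of $\mathcal T$ has one stop. The group $\Gamma$ acts freely on oriented edges. Order the edges at a vertex $a$ by $(a,b)<(a,c)$ if $a,b,c$ are in positive cyclic order. Let $\tA$ be the graded category whose objects are the edges, with one \emph{path} $e\to f$ whenever $e<f$ at a vertex. Paths at the same vertex are concatenated, and other composites of paths vanish. Paths between consecutive edges are \emph{arrows}.

The orbit category $\tA/\Gamma$ is $A$, the special loops coming from the involutions. For $K\subset\Gamma$ put $\W_K=\per(\tA/K)$. We regard its objects as $K$-equivariant DG $\tA$-modules, so that there are induction functors $\Ind_K^{K'}$.

We use three facts about smooth surfaces from \cite[\S\S3--4]{HKK}. A graded curve with a local system defines an object which is independent of the dissection, and cones of boundary paths correspond to joining curves. If there are no full stops, every indecomposable twisted complex is given by such a curve (Theorem 4.3 there). Removing a stop is the quotient by the boundary arc around it, and sends curves to the same curves (\S3.5 there).

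\subsection{Lines and their morphisms}

A \emph{line} is a geodesic whose ends are marked points or fixed points of hyperbolic elements, other than the axis of a full stop. It is \emph{finite} if both ends are marked, and \emph{periodic} if it is the axis of an element of $\Gamma$. A line $\ell$ determines a reduced edge path in $\mathcal T$ with the same ends. A grading of $\ell$ then determines the string complex
\[
X_\ell=\textstyle\bigoplus_{e\in\ell}P_e[d_e],
\]
where $P_e$ is representable and the differential consists of the paths between successive edges of $\ell$.

The stabilizer $H$ of a finite or periodic line is $1$, $\Z_2$, $\Z$ or $D_\infty$. Suppose it preserves the grading, which is automatic unless $H=\Z$. Then it acts on $X_\ell$ by permuting the summands. For a finite-dimensional $H$-module $V$ put
\[
X(\ell,V)=\Ind_H^\Gamma(X_\ell\otimes V).
\]
This is a one-sided twisted complex of summands of representables, unless $\ell$ is periodic and all its paths point the same way. In that case one path factors as $e\to f\to e'$, since $\ell$ is not the axis of a full stop. Replacing it by $e\to f\xleftarrow{\mathrm{id}}f\to e'$ gives a homotopy equivalent one-sided twisted complex. Thus $X(\ell,V)\in\W(\bS)$, and morphisms out of it are computed by equivariant maps. For $H\subset K$, and a subgroup $H'\subset K$ preserving a graded line $\ell'$, this gives
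\begin{multline}\label{homformula}
\Hom^\bullet\bigl(\Ind_H^K(X_\ell\otimes V),\Ind_{H'}^K(X_{\ell'}\otimes V')\bigr)\\
=\bigoplus_{g\in H\backslash K/H'}\mathrm H^\bullet\Bigl(\Hom\bigl(X_\ell\otimes V,g(X_{\ell'}\otimes V')\bigr)^{H\cap gH'g^{-1}}\Bigr).
\end{multline}
The complex $\Hom(X_\ell,X_\ell)$ is the cellular cochain complex of an interval or of $\mathbb R$. So a term with $g\ell'=\ell$ and $gH'g^{-1}=H$ equals $\Ext^\bullet_H(V,V')$.

For the other terms, let $\ell^+$ be obtained from $\ell$ by pushing its marked ends slightly in the positive direction.

\begin{lemma}\label{morphisms}
Let $\ell,\ell'$ be lines with finitely many common edges.
\begin{enumerate}
\item The cohomology of $\Hom(X_\ell,X_{\ell'})$ is one-dimensional if $\ell$ crosses $\ell'^+$, and zero otherwise. Its degree is the intersection index.
\item Suppose both lines pass through the fixed point $x$ of an involution $s$, lying on the edge $e$. Choose one of the two halves of $\mathcal T$ cut at $x$, and call the corresponding half of each line positive. Then $s$ acts on this cohomology by $+1$ if the positive half of $\ell'^+$ is obtained from that of $\ell$ by a positive rotation through less than $\pi$. Otherwise it acts by $-1$.
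\end{enumerate}
\end{lemma}

\begin{proof}
The complex involves only edges adjacent to the overlap of the two edge paths, so we may truncate both lines. Then (1) is the usual computation in a smooth disk, that is, in type $\mathrm A$.

Part (2) is clear for $\ell=\ell'$. Otherwise consider an end of the overlap, with last common edge $e_1$ and continuing edges $f$ of $\ell$ and $f'$ of $\ell'$. If a line ends there, regard its continuation as lying between the last and the first edge at that vertex. The complex consists of the cellular cochains of the overlap and, at each end, those of the paths $e_1\to f'$, $f\to e_1$, $f\to f'$ which exist. Inspecting the six orders of $e_1,f,f'$ shows that it computes the cohomology of the overlap if $(e_1,f,f')$ is positively cyclically ordered. Otherwise it computes the cohomology relative to the two endpoints. The involution reverses the overlap, so it acts by $+1$ in the first case and by $-1$ in the second.
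\end{proof}

A \emph{tagged line} is a pair $(\ell,\chi)$, where $\ell$ is finite or has stabilizer $D_\infty$, and $\chi$ is a character of the stabilizer. Its \emph{ray} at an orbifold point $x\in\ell$ is its positive half if $\chi(s)=1$, and the other half if $\chi(s)=-1$. We call the choice in Lemma~\ref{morphisms}(2) a \emph{convention} at $x$. The other convention reverses all rays. The lemma gives the following \emph{ray rule}.
\begin{quote}
A crossing at $x$ contributes a morphism from $(\ell,\chi)$ to $(\ell',\chi')$ exactly when the ray of $\ell'^+$ is obtained from the ray of $\ell$ by a positive rotation through less than $\pi$.
\end{quote}

Intersection indices assign a \emph{degree} to each positive angle from one graded line to another, including angles at marked points. Degrees add when angles are concatenated. The angle $\pi$ from a graded line to itself has degree $1$. The angles of an $N$-gon have total degree $N-2$, by the Poincar\'e--Hopf formula.

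\begin{lemma}\label{local}
Let $K$ contain the stabilizer $H$ of $\ell$ and act freely on the marked points, and let $V$ be indecomposable. Then $\End^0(\Ind_H^K(X_\ell\otimes V))$ is finite-dimensional and local, with the same residue field as $\End_H(V)$.
\end{lemma}

\begin{proof}
Only finitely many $K$-orbits of edges occur. The paths between them span a finite-dimensional nilpotent ideal.

For lines through an edge $e$, write $\ell_1\le\ell_2$ if some closed map $X_{\ell_1}\to X_{\ell_2}$ has a nonzero component $P_e\to P_e$. This relation is transitive. It is antisymmetric because closed degree zero endomorphisms of $X_{\ell_1}$ are scalars: if $\ell_1\le\ell_2\le\ell_1$, each complex is a retract of the other, so $\ell_1=\ell_2$. Modulo paths, a closed endomorphism of the induced object is therefore triangular, with diagonal blocks given by one element of $\End_H(V)$. It is invertible exactly when that element is.
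\end{proof}

\section{Formal generators and derivations}\label{sec:der}

From now until the end of Section~\ref{sec:diss}, $\bS$ is not exceptional.

\subsection{Classes in the Grothendieck group}

\begin{lemma}\label{K0}
Let $T$ be a formal generator and let $P\in\add T$ be indecomposable with $\End^\bullet(P)$ finite-dimensional. There is a homomorphism $K_0(\W(\bS))\to\Z$ sending $[P]$ to $1$, and sending to $0$ every other such object which is not a shift of $P$.
\end{lemma}

\begin{proof}
Identify $\W(\bS)$ with $\per B$ and $\add T$ with the finitely generated graded projective $B$-modules. Let $\kappa$ be the residue division ring of $\End^\bullet(P)$; it lies in degree zero. The functor $Q\mapsto\Hom^\bullet(P,Q)/\operatorname{rad}(P,Q)$ on $\add T$ is tensor product with a graded $(B,\kappa)$-bimodule. It therefore extends to an exact functor $\per B\to\per\kappa$. Take Euler characteristics.
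\end{proof}

Consider a boundary component with exactly one stop and winding number zero. Let $\ell$ be its axis, and let $L$ be the object given by the boundary arc around the stop. By \eqref{homformula}, $\End^\bullet(L)$ is two-dimensional, $\End^\bullet X(\ell,V)=\Ext^\bullet_\Z(V,V)$, and $X(\ell,V)$ is orthogonal to all boundary arcs. The edge path of $\ell$ is obtained by joining translates of that of $L$ and cancelling, so
\begin{equation}\label{class}
[X(\ell,V)]=\pm\dim V\cdot[L].
\end{equation}

\begin{lemma}\label{decomposition}
Every formal generator $T$ has the same additive closure as a finite sum of objects $X(\ell,V)$ with $V$ indecomposable.
\end{lemma}

\begin{proof}
First suppose there are no cusps, and let $T$ be any object. Choose a torsion-free subgroup $\Gamma_0$ of index at most $2$. The restriction of $T\oplus T[1]$ to $\Gamma_0$ has class zero, so it is represented by a twisted complex \cite{Th}. By \cite[Theorem 4.3]{HKK} it is a sum of curves with local systems. If there are full stops, we apply that theorem after replacing each by one boundary stop and adding an arc to the new marked interval. No summand involves a new arc, as one sees by mapping to its simple module. Now $T$ is a summand of the induction of this restriction. Lemma~\ref{local} and the Krull--Schmidt theorem give the claim.

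In general, add a stop to each cusp, obtaining $\bS'$. Stop removal is equivariant and identifies $\W(\bS)$ with the idempotent completion of $\W(\bS')$ modulo the new boundary arcs. By \cite{Th}, $T\oplus T[1]$ is the image of an object of $\W(\bS')$, which we decompose as above.

Consider a summand whose line is not the axis of a cusp. Its image is zero or is induced from an $H$-equivariant object whose restriction to $H\cap\Gamma_0$ is $X_\ell\otimes V$. Such an object is a summand of the induction of its restriction. Since $\End^0_H(X_\ell\otimes V')=\End_H(V')$, it again has the required form.

A summand on the axis of a cusp is orthogonal to the arcs which are killed, so its endomorphism algebra is unchanged. Its image has class zero by \eqref{class}. Lemma~\ref{K0} rules it out.
\end{proof}

\subsection{Derivations on covers}

Let $\mathcal X$ be a set of objects of a DG category $\mathcal C$, and let $D$ be a degree zero derivation of the graded category $\mathrm H^\bullet\mathcal X$. We say that $D$ \emph{lifts to $\mathcal C$} if some Hochschild $1$-cocycle of $\mathcal C$ has arity zero component vanishing on $\mathcal X$ and arity one component inducing $D$. If that cocycle is a coboundary, then $D$ is \emph{inner}:
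\[
Df=c_Yf-fc_X\qquad\text{for }f\colon X\to Y,\quad\text{with }c_X\in\End^0(X).
\]

\begin{lemma}\label{transfer}
Let $T$ be a formal generator and let $D$ be a derivation of a generating full subcategory of $\add T$. Let $\mathcal X$ be a set of objects of $\W_K$ whose inductions to $\Gamma$ lie in this subcategory. If $D$ preserves the subspaces $\Hom^\bullet_{\W_K}(X,Y)$ for $X,Y\in\mathcal X$, then its restriction to them lifts to $\W_K$.
\end{lemma}

\begin{proof}
On graded projective modules over $\End^\bullet(T)$ the differential vanishes, so $D$ is itself a Hochschild cocycle. Restriction of Hochschild cochains to a generating subcategory is a surjective quasi-isomorphism \cite{Ke}. Hence $D$ lifts to a cocycle $b$ on $\W(\bS)$.

As a bimodule over $\tA/K$, the category $\tA/\Gamma$ is the direct sum of $\tA/K$ and the components indexed by $\Gamma\smallsetminus K$. This gives a retraction of DG $\W_K$-bimodules
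\[
\rho\colon\Hom(\Ind X,\Ind Y)\longrightarrow\Hom(X,Y).
\]
Then $\rho\circ b\circ\Ind$ is the required cocycle.
\end{proof}

Let $\Gamma'\subset\Gamma$ be the subgroup generated by the involutions. The quotient $G=\Gamma/\Gamma'$ is the fundamental group of the topological surface $|S|$, so it is free. The group $\Gamma'$ acts freely on the marked points, because a loop around a cusp has infinite order in $G$.

\begin{lemma}\label{inner}
If a derivation on finitely many objects of $\W_{\Gamma'}$ lifts to $\W_{\Gamma'}$, then it is inner.
\end{lemma}

\begin{proof}
The objects lie in the subcategory generated by a finite subtree of $\mathcal T/\Gamma'$. This is the Fukaya category of a disk with $n$ stops and $r$ orbifold points. Since $\bS$ is not exceptional, we can arrange $(n,r)\ne(1,2)$.

Dissect the disk by a fan of arcs from one marked interval. After shifting and rescaling, the resulting algebra is Morita equivalent to the incidence algebra of an ordinal sum of $n-1$ points and $r$ two-element antichains. Its Hochschild cohomology is the cohomology of the nerve of this poset \cite{GS}. The nerve is contractible for $n\ge2$ and is $S^{r-1}$ for $n=1$. Thus $\HH^1=0$.
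\end{proof}

\subsection{Removing closed curves}

\begin{proposition}\label{bands}
After applying an autoequivalence, every formal generator $T$ has the same additive closure as a sum of objects $X(\ell,\chi)$ given by tagged lines. No autoequivalence is needed unless some boundary component has exactly one stop and winding number zero.
\end{proposition}

\begin{proof}
Let $X(\ell,V)$ be a summand as in Lemma~\ref{decomposition}, with $\ell$ periodic and stabilizer $H$. Let $D$ be the derivation $f\mapsto|f|f$.

\emph{Step 1: $H=D_\infty$.} Recall that the indecomposable $\Bbbk D_\infty$-modules are uniserial, that their endomorphisms are multiplications by central elements, and that only the four characters have no self-extensions. By Lemmas~\ref{transfer} and~\ref{inner}, $D$ is inner on the endomorphisms of $\Ind_H^{\Gamma'}(X_\ell\otimes V)$. Applying the bimodule retraction, it is inner on $\Ext^\bullet_H(V,V)$. An inner derivation vanishes on $\Ext^1_H(V,V)$, since endomorphisms act centrally, whereas $D$ is the identity there. So $V$ is a character.

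\emph{Step 2: $H=\Z$, with at least two $H$-orbits of marked points on each side of $\ell$.} Choose an $H$-invariant subtree with finite quotient which contains the edges of $\ell$ and two such orbits on each side. It generates in $\W_H$ the Fukaya category of an annulus with winding number zero and at least two stops on each boundary component. This is $\per\Lambda$, where $\Lambda$ is the path algebra of two parallel paths of lengths at least two. Up to shift, $X_\ell\otimes V$ is the module $M$ with $V$ at every vertex, on which one arrow acts by a generator $z$ of $H$ and all others by the identity.

By Lemma~\ref{transfer}, $D$ lifts to a cocycle on $\per\Lambda$. The indecomposable projectives have no self-extensions, so we may assume that its arity zero component vanishes on them. The cocycle then extends $D$ to the category consisting of $M$ and these projectives. There are no paths parallel to an arrow. After subtracting a coboundary supported on the projectives, the derivation therefore multiplies the distinguished arrow by some $\alpha\in\Bbbk$ and kills the others.

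It acts on all the spaces $\Hom(P_i,M)=V$ by one operator $\nabla$, with $[\nabla,z]=\pm\alpha z$. On the endomorphism $z$ of $M$ we have $0=Dz=[\nabla,z]$. Hence $\alpha=0$, and the class in $\HH^1(\Lambda)$ vanishes. So $D$ is inner on $\Ext^\bullet_\Z(V,V)$. This is impossible, since $\Ext^1_\Z(V,V)\ne0$ and endomorphisms act centrally.

\emph{Step 3: the remaining case.} If an open interval at infinity bounded by $\ell$ contains a limit point of $\Gamma$, it contains infinitely many $H$-orbits of marked points. Otherwise it covers a boundary component. By Step 2, $\ell$ is therefore the axis of a boundary component with exactly one stop, and its winding number is zero. Lemma~\ref{K0} and \eqref{class} give $\dim V=1$ and $L\notin\add T$. We construct an autoequivalence which sends $L$ to $X(\ell,V)$, up to shift, and fixes the boundary arcs of all other stops. Applying its inverse increases the number of boundary arcs in $\add T$, so finitely many repetitions finish the proof. Such autoequivalences also occur in \cite{Op2}.

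Let $e_0\to\dots\to e_r$ be the sides and corners of the polygon of $\Delta_0$ containing the stop. They form the string complex $L$. We may choose $\Delta_0$ so that $r\ge1$ for all boundary components with one stop. Indeed, if $r=0$, slide one end of $e_0$ along the neighbouring edge. Such an edge exists because $\bS$ has a periodic line. This turns the monogon into a bigon and creates no new monogon with a boundary stop.

Let $\Omega\to A$ be the Bardzell model \cite{Ba,Ta}. Over the objects and special loops, it is free on the \emph{antipaths}, that is, on the sequences of consecutive corners of a polygon. The differential of an antipath is the signed sum of its splittings into two. The antipath $p$ from $e_0$ to $e_r$ is maximal, so it occurs in no differential. Let $q$ be the maximal path at the marked point of our boundary component, which may be trivial. It is parallel to $p$, and has the same degree because the winding number is zero.

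Thus $p\mapsto p+\lambda q$, with all other generators fixed, defines a DG endomorphism $F_\lambda$ of $\Omega$. If $r\ge2$, then $q$ does not involve $p$ and $F_{-\lambda}$ is its inverse. If $r=1$, then $q$ is a nontrivial path annihilated by every arrow. It is not a translate of $p$, as $\bS$ is not exceptional. So $F_{-\lambda}$ is inverse to $F_\lambda$ on cohomology.

The functor $F_\lambda$ adds the component $\lambda q$ to the twisted complex $L$. As $\lambda$ ranges over $\Bbbk^\times$, this gives the closed curve $\ell$ with each local system of rank one. The other boundary arcs do not involve $p$ and are fixed.
\end{proof}

\subsection{Purity}

Let $T=\bigoplus_iX(\ell_i,\chi_i)$ be a sum of tagged lines, pairwise inequivalent under $\Gamma$. Their stabilizers lie in $\Gamma'$. So each summand has lifts $\bar X_\alpha\in\W_{\Gamma'}$, indexed by pairs $\alpha=(i,g)$ with $g\in G$, and $\End(T)$ is a $G$-graded DG algebra. We call $T$ \emph{pure} if there are integers $\lambda(\alpha)$ such that
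\[
\Hom^d(\bar X_\alpha,\bar X_\beta)\ne0\quad\Longrightarrow\quad d=\lambda(\beta)-\lambda(\alpha).
\]
Equivalently, the lifts can be regraded so that all morphisms between them have degree zero.

\begin{proposition}\label{purity}
A generator $T$ of this form is formal if and only if it is pure.
\end{proposition}

\begin{proof}
Suppose $T$ is pure, and take a $G$-graded minimal model of $\End(T)$. A product $\mu_n$ of morphisms leading from $\bar X_\alpha$ to $\bar X_\beta$ has degree $\lambda(\beta)-\lambda(\alpha)+2-n$. Hence it vanishes for $n\ne2$.

Suppose $T$ is formal. Form the graph with vertices $\alpha$ and an edge $\alpha\to\beta$ labelled $d$ whenever $\Hom^d(\bar X_\alpha,\bar X_\beta)\ne0$. We must show that the signed sum of the labels along every closed walk is zero. Otherwise these sums generate $N\Z$, with $N>0$, on some component $C$.

Modulo $N$, the labels on $C$ are the differences of a function $\lambda\colon C\to\Z/N$. The stabilizer of $C$ in $G$ changes $\lambda$ by a homomorphism to $\Z/N$. This stabilizer is free and acts freely on vertices. We can therefore lift the homomorphism to $\Z$, and then lift $\lambda$ equivariantly. The new integer labels
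\[
c=\bigl(d-\lambda(\beta)+\lambda(\alpha)\bigr)/N
\]
are invariant under the stabilizer, and their signed sum along some closed walk is $1$. Extend them $G$-invariantly to the translates of $C$, and by zero elsewhere. They are additive under composition, so multiplication by $c$ is a derivation of $\End^\bullet(T)$.

By Lemmas~\ref{transfer} and~\ref{inner}, this derivation is inner on the lifts in our closed walk. By Lemma~\ref{local}, the endomorphisms defining it are scalars $\kappa_\alpha$ plus nilpotents. Comparing eigenvalues gives $c=\kappa_\beta-\kappa_\alpha$ in $\Bbbk$ on each edge. Summing along the walk gives $1=0$, a contradiction.
\end{proof}

\section{Pure dissections}\label{sec:diss}

\subsection{Definition}

An \emph{arc} is the image in $S$ of a finite line or of a line with stabilizer $D_\infty$. Each of its two ends is a marked point or an orbifold point. In a system of arcs, an end is \emph{free} if it is not at a cusp and no other end arrives at the same point.

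\begin{definition}\label{def:pure}
Let $\Delta$ be a finite set of simple arcs which meet only at their ends, such that every marked point and every orbifold point is an end. Choose a tangent direction at each orbifold point, its \emph{orbifold stop}. If this direction is tangent to an arc, the arc is \emph{doubled} at that end. Otherwise the stop belongs to the complementary region into which it points. We call $\Delta$ a \emph{pure dissection} if the following hold.
\begin{enumerate}
\item[(P1)] Each region is a disk containing exactly one boundary stop or orbifold stop, or an annulus containing a full stop and no other stop.
\item[(P2)] No arc is doubled at both ends, and every doubled arc has a free end.
\item[(P3)] Each region containing an orbifold stop lifts to a triangle in $\mathbb H$. If that stop is at a free end of an arc, then the arc is doubled at its other end.
\end{enumerate}
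\end{definition}

In (P3), the two sides of an arc with a free end at an orbifold point lift to a single side of the triangle.

At one lift of each orbifold point, choose a convention and one of the two closed half-planes bounded by the orbifold stop. Give each arc all the tags whose rays lie in these half-planes, and choose gradings. This yields one tagged line for an ordinary arc and two for a doubled arc. We let $T_\Delta$ be the sum of the corresponding objects. Everything below holds for all of these choices.

\subsection{Pure generators come from dissections}

\begin{proposition}\label{necessary}
Every pure generator $T$ is of the form $T_\Delta$ for a pure dissection $\Delta$.
\end{proposition}

\begin{proof}
Call the $\Gamma$-translates of the lines of $T$ the \emph{$T$-lines}. Grade their tagged versions $\Gamma'$-invariantly so that all morphisms have degree zero.

\emph{Step 1: local structure.} Two $T$-lines cross only at orbifold points. Any other crossing has trivial stabilizer and gives morphisms in both directions, of total degree $1$. So $T$ defines a system $\Delta$ of simple arcs meeting only at their ends.

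The rays of $T$ at an orbifold point lie in a closed half-plane. Otherwise consecutive rays would form angles less than $\pi$ and give a cycle of morphisms of total degree $2$. Take the boundary of such a half-plane as the orbifold stop, and choose it tangent to a $T$-line only if $T$ has two opposite rays there.

Two characters of $D_\infty$ which differ on both generating involutions have a nonzero $\Ext^1$ in both directions, again of total degree $2$. So a line carries at most two tags, and these differ at exactly one end $x$ of the arc, where it is doubled.

Let $X_0$ and $X_1$ be these two copies, with first and last ray at $x$ respectively. Let $\delta$ be the degree of the zero angle from $X_0$ to $X_1$. If the end at $x$ is not free, there are morphisms $X_0\to Y\to X_1$ whose angles add up to $\pi$, so $\delta=-1$. If the other end is not free, another line has morphisms in the same direction with both copies, so $\delta=0$. This proves (P2).

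\emph{Step 2: regions.} Since $T$ generates, every DG module $Y$ with $\Hom^\bullet(T,Y)=0$ is acyclic. We apply this to several test modules. A module induced from a line is not acyclic, by Lemma~\ref{morphisms}(1).

(a) \emph{Every marked point $m$ is an end of a $T$-line.} Take the $\tA$-module which is one-dimensional on the edges at $m$ and zero elsewhere, with the paths at $m$ acting bijectively. It receives morphisms from $X_\ell$ only if $\ell$ ends at $m$. Induce it to $\Gamma$.

(b) \emph{Every periodic $T$-line $\ell$ meets another $T$-line.} Otherwise take $Y=X(\ell,V)$, where the generating translation has no eigenvalue $\pm1$ on $V\neq 0$.

Let $R$ be a component of the complement of the $T$-lines in $\mathbb H$. It is convex. An \emph{exit} of $R$ is a stop at infinity adjacent to $R$, an orbifold point in $R$, or an orbifold point on $\partial R$ whose stop points into $R$.

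(c) \emph{$R$ has at most one exit.} Join two exits by a geodesic segment.

Suppose first that its interior lies in $R$. Prolong it to a complete geodesic $\kappa$, invariant under the group $K$ generated by the involutions at those of its ends which are orbifold points. At such an end on $\partial R$, all rays of $T$ lie strictly on one side of $\kappa$. Choose the ray of $\kappa$ from which they are reached by positive rotations through less than $\pi$. These choices, made arbitrarily at exits inside $R$, define a character $\chi$ of $K$. If $\kappa$ ends in stops, move its ends back to the initial points of those intervals. This gives a line $\ell$ such that $\ell^+$ meets the $T$-lines as $\kappa$ does. By \eqref{homformula} and the ray rule, $Y=\Ind_K^\Gamma(X_\ell\otimes\chi)$ satisfies $\Hom^\bullet(T,Y)=0$, a contradiction.

Suppose next that the segment lies on a $T$-line $\ell$. It has no orbifold point in its interior. Indeed, no other $T$-line would pass through such a point, so by (b) its involution would exchange the two ends of the segment, and other $T$-lines would pass through them. The stop at one end would then point into the sectors on both sides of the segment, which is impossible.

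So the segment lifts an arc, which is not doubled and has a single tag $\chi$. At one end the ray of $\chi$ is the last ray of $T$, and at the other end it is the first. Let $\chi'$ differ from $\chi$ at the former end only. By the ray rule, $X(\ell,\chi')$ receives no morphisms from other $T$-lines. Also $\Ext^\bullet_{D_\infty}(\chi,\chi')=0$. This is again a contradiction.

(d) \emph{If $R$ has no exit, its stabilizer is trivial.} An involution preserving $R$ would have its fixed point in $R$. A parabolic element is excluded by (a). The axis $\ell$ of a hyperbolic element would lie in the closure of $R$ and cross no $T$-line. It is not a $T$-line by (b), and it is not the axis of a full stop because $R$ has no exit. Then $Y=\Ind_1^\Gamma X_\ell$ gives a contradiction.

By (c), the stabilizer of a region with an exit fixes that exit. A region with a stop at infinity therefore maps to a disk or an annulus as in (P1). By (c) and (d), every other region is a polygon with $N\ge3$ vertices.

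\emph{Step 3: angles.} We compute the total degree $N-2$ of the angles of such a polygon $R$.

A side has a well-defined grading unless its arc is doubled with $\delta=-1$. In that case the other end of the arc is free. It cannot be a marked point, since $R$ has no stop at infinity. So it is an orbifold point in the interior of the side, and it is the exit of $R$. Grade this side as $X_0$. The angle out of it has degree zero, and the angle into it has degree $-\delta=1$.

An angle containing an orbifold stop is complementary to a morphism, so it has degree $1$. Every other angle is a morphism and has degree zero.

Hence $N-2=1$ if the exit is at a vertex or at the free end of an arc doubled at its other end. In all other cases $N-2=0$, which is impossible. In particular, every region has an exit and no region contains an orbifold point. This proves (P1) and (P3), and $T=T_\Delta$ by Step 1.
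\end{proof}

\subsection{Dissections give pure generators}

Let $\Delta$ be a pure dissection. Form a smooth surface $\widehat S$ by replacing each orbifold point by a boundary circle with one stop, placed in the direction of the orbifold stop. Replace each doubled arc by two parallel copies, with that stop in the bigon between them. By (P1), every region now contains exactly one stop. Thus $\widehat S$ retracts onto the union of the arcs and the unstopped boundary. It is also homotopy equivalent to the quiver $Q$ whose vertices are the arcs and whose arrows are the corners without stops.

\begin{proposition}\label{ispure}
The object $T_\Delta$ is pure.
\end{proposition}

\begin{proof}
By \eqref{homformula} and the ray rule, $\End^\bullet(T_\Delta)$ has a basis consisting of the identities and the concatenations of consecutive corners at one point. The only concatenations omitted are, for each doubled arc, the two which join corresponding ends of its copies. Let $\theta$ be the degree function on corners.

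Define a second function $\theta'$ on corners as follows. For an arc doubled at $x$ whose end at $x$ is free, give the corner at $x$ the value $1$. For any other doubled arc, give the corner in the bigon the value $-1$. Give all other corners the value $0$. By (P2), a corner with nonzero value is at a free end. So it occurs in no basis morphism.

For an orbifold point $x$, let $q_x$ be the sequence of corners at $x$. Let $p_x$ be the sequence of the $n$ corners without stops in the region containing the stop of $x$. The new boundary circle is represented in $Q$ by $q_xp_x^{-1}$, and the angle formulas give
\[
\theta(q_x)-\theta(p_x)=2-n.
\]
The same identity holds for $\theta'$. For a bigon, $n=1$ and the identity holds by definition. For a triangle as in (P3), let $r$ be the number of free doubled ends on its sides, so that $\theta'(p_x)=r$. If the stop is at a vertex, then $n=2+r$ and $\theta'(q_x)=0$. If it is on a side, then $n=3+r$ and $\theta'(q_x)=-1$.

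So the cocycle $\theta-\theta'$ on $Q\simeq\widehat S$ vanishes on the new boundary circles, and its class comes from $|S|$. On the cover with group $G$ it is the coboundary of an integer function $\lambda$ on the lifted arcs. Since $\theta'$ vanishes on basis morphisms, $\lambda$ exhibits $T_\Delta$ as pure.
\end{proof}

\begin{proposition}\label{generates}
The object $T_\Delta$ generates $\W(\bS)$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the thick subcategory it generates. Define a graph whose vertices are the marked points and the pairs $(x,\epsilon)$, where $x\in\mathbb H$ is an orbifold point and $\epsilon$ is a convention at $x$. Each summand of $T_\Delta$ and each segment lifting its arc give an edge. At an orbifold end $x$, attach this edge to the pair $(x,\epsilon)$ for which its ray points along the segment. This graph is the preimage of the arcs in the $\Gamma$-cover of $\widehat S$, with the unstopped boundary components contracted. So it is connected.

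Fix a marked point $m$. Call a marked point $m'$ \emph{good} if $m'=m$ or $\Ind_1^\Gamma X_{(m,m')}\in\mathcal N$. Call $(x,\epsilon)$ \emph{good} if the line through $m$ and $x$, tagged so that its $\epsilon$-ray points to $m$, gives an object of $\mathcal N$. We claim that if one end of an edge is good, then so is the other.

For an edge between marked points, this is the exact triangle of three arcs in a disk.

Consider an edge between $m'$ and $(x,\epsilon)$, and let $s$ be the involution at $x$. The case $m'=m$ is trivial. If $m'=sm$, then $\Ind_1^\Gamma X_{(m,m')}$ is the sum of the two objects with opposite tags, and the claim follows. Otherwise the ray rule gives an $s$-equivariant morphism, in one of the two directions, between the lines $(m,sm)$ and $(m',sm')$ tagged towards $m$ and $m'$. Up to shift its cone is $X_{(m,m')}\oplus X_{(sm,sm')}$, with $s$ exchanging the summands. Induction to $\Gamma$ gives the required exact triangle.

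Finally consider an edge between $(x,\epsilon)$ and $(y,\epsilon')$, on a line $\ell$ with stabilizer $H=D_\infty$. Let $\alpha,\beta\in\W_H$ be induced from the lines through $m,x$ and through $m,y$, both tagged towards $m$. We may assume that the triangle $m,x,y$ is positively oriented. The angle at $m$ then gives a morphism $\alpha\to\beta$, with cone $C$.

Restricted to the translations in $H$, this morphism has nonzero components along both boundary paths between two arcs of an annulus. So the restriction of $C$ is the core curve $\ell$ with a local system of rank one. As in Lemma~\ref{decomposition}, $C\simeq X_\ell\otimes\chi$ for a character $\chi$. The morphisms $\beta\to C\to\alpha[1]$ are nonzero. By the ray rule, the rays of $\chi$ at $y$ and at $x$ both point along the segment $xy$. Hence $\Ind_H^\Gamma C$ is, up to shift, the summand of $T_\Delta$ defining our edge. This proves the claim.

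Every marked point is therefore good, for every choice of $m$. So $\mathcal N$ contains the arcs of $\Delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Propositions~\ref{purity}, \ref{ispure} and~\ref{generates}, each $T_\Delta$ is a formal generator. The converse follows from Propositions~\ref{bands}, \ref{purity} and~\ref{necessary}.
\end{proof}

\section{Derived equivalences of graded algebras}\label{sec:equiv}

Theorem~\ref{main} concerns DG categories. The next result lets us start from an arbitrary $\Bbbk$-linear triangle equivalence.

\begin{proposition}\label{enhancement}
Let $A$ be the algebra of a standard dissection and let $B$ be a DG algebra. If there is a triangle equivalence $\Phi\colon\per A\to\per B$, then $\per A$ and $\per B$ are quasi-equivalent DG categories.
\end{proposition}

\begin{proof}
We may change the standard dissection so that each full stop is cut off by a single loop based at a marked interval \cite[\S5.3]{BSW}. We construct a DG functor from the Bardzell model $\Omega$ to $\per B$ which agrees with $\Phi$ on objects, special loops and arrows. These generate $A$, so the functor will be quasi-fully faithful, with generating image.

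Represent the image of each arc $e$ by an object $E_e$. For an arc with a special loop, choose $E_e$ to be the direct sum of its two eigenobjects, so that the loop acts strictly. Every remaining generator of $\Omega$ belongs to one polygon, and its differential involves only that polygon. We can therefore treat the polygons separately.

For a disk with corners $e_0\to\dots\to e_r$, images of the antipaths amount to a one-sided twisted complex on $E_{e_0},\dots,E_{e_r}$ whose consecutive components represent the images of the arrows. Let $Y_j\in\per A$ be the string complex on $e_0,\dots,e_j$. Suppose $\Phi(Y_j)$ has been represented by such a twisted complex, compatibly with the map from $E_{e_j}$. The object $Y_{j+1}$ is the cone of a morphism from a shift of $Y_j$ to a shift of $e_{j+1}$, which restricts to the next arrow on $e_j$. Represent the image of this morphism by a cocycle and take its cone. This completes the induction step.

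For an annulus, the loop has endomorphism algebra $\Bbbk[u]/(u^2)$. In a strictly unital minimal model of its image, $\mu_n(u,\dots,u)$ has degree $n(|u|-1)+2$. For $n\ge3$ this is neither $0$ nor $|u|$. So the endomorphism algebra of the image is formal, which provides the images of the antipaths $u^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebras} and Corollary~\ref{gentle}]
By Proposition~\ref{enhancement}, $\per B\simeq\per A$ holds exactly when $B$ is the cohomology algebra of a formal generator of $\W(\bS)$. Apply Theorem~\ref{main}. Objects with the same additive closure have graded Morita equivalent endomorphism algebras. In the finite-dimensional basic case, the Krull--Schmidt theorem identifies their summands up to shift.

The surface of an algebra as in Corollary~\ref{gentle} is smooth and has a boundary stop. On a smooth surface, (P2) and (P3) are empty and (P1) describes the standard dissections. Their algebras $B_\Delta$ are graded gentle \cite[\S3.4]{HKK}.
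\end{proof}

\section{An algebra not given by a formal dissection}\label{sec:counter}

\begin{proof}[Proof of Theorem~\ref{counter}]
\emph{The derived equivalence.} The fan dissection identifies $\W(\bS)$ with the derived category of a quiver of type $\widetilde{\mathrm D}_{n+2}$. This is also the derived category of the weighted projective line of type $(2,2,n)$, with equation $x_3^n=x_1^2-x_2^2$ \cite{GL}. Consider the simple sheaves
\[
S_1=\mathcal O(\vec x_1)/\mathcal O,\qquad S_2=\mathcal O(\vec c\,)/\mathcal O(\vec c-\vec x_2),
\]
and the object
\[
T=S_1[-1]\oplus\bigoplus_{j=0}^n\mathcal O(j\vec x_3)\oplus S_2 .
\]
The sheaves $S_1,S_2$ are exceptional and mutually orthogonal. The only nonzero morphisms between them and the listed line bundles are the one-dimensional spaces $\Ext^1(S_1,\mathcal O(j\vec x_3))$ and $\Hom(\mathcal O(j\vec x_3),S_2)$. The thick closure of $T$ contains $\mathcal O(\vec x_1)$ and $\mathcal O(\vec x_2)$, and hence the canonical tilting bundle. So $T$ is a tilting object. Taking $v=x_1^2$ and $w_j=x_3$ gives $\End(T)\simeq B_n$.

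Order the vertices as $a<0<\dots<n<b$ and let $P_i$ be the corresponding projectives. For $i<j$ we have $\dim\Hom(P_i,P_j)=1$, except that
\[
\dim\Hom(P_0,P_n)=2,\qquad\Hom(P_a,P_b)=0.
\]
There are no morphisms in the opposite direction.

\emph{Formal dissections.} Suppose $\mathrm H^\bullet(\mathbf A_\Delta)$ is graded Morita equivalent to $B_n$. We use only the following parts of the definitions in \cite[\S\S7.1, 8.1, 8.2]{BSW}. Each polygon contains exactly one boundary stop or orbifold stop, and in the latter case it has two or three sides. Morphisms have a basis of identities and paths between the linearly ordered ends at each marked interval or orbifold point. The differential does not involve endomorphisms of an arc. If there are no loops, it only cancels the two paths between \emph{twins}, the sides of a bigon containing an orbifold stop.

There are $n+2$ polygons, so an Euler characteristic count gives $n+3$ arcs. Each of the $n$ marked intervals and both orbifold points is an end of some arc.

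\emph{There are no loops.} A loop has a two-dimensional endomorphism algebra, so it corresponds to a sum of shifts of $P_a$ and $P_b$. Every other arc then has morphisms both to and from it. An arc which is not a loop thus has an end between the two ends of the loop. Two loops have two-dimensional morphism spaces in both directions, so they are nested.

Hence the outermost loop has all other arcs on one side. The other side is a monogon containing either the orbifold stop at its base point or all $n$ boundary stops. Both are impossible.

\emph{The configuration.} The arcs now correspond bijectively to $a,0,\dots,n,b$. For two arcs which are not twins, the number of common endpoints is the total dimension of the morphisms between them. So $0$ and $n$ have the same two endpoints. Each of the other $n+1$ arcs has exactly one end at these two points. We call its other end \emph{outer}. The outer ends must cover the remaining $n$ points.

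If $a$ and $b$ had no common endpoint, each of $1,\dots,n-1$ would share its outer end with $a$ or $b$. There would then be only two outer ends, contrary to $n\ge3$. So $a$ and $b$ are twins, and the outer ends of $1,\dots,n-1$ are distinct from theirs and from each other. Consequently all arcs meet at one point $x$, in the order $a,0,1,\dots,n,b$. The twins are not consecutive there, so $x$ is an orbifold point whose stop lies between them.

The arcs $0$ and $n$ enclose a disk, and they separate $a,b$ from $1,\dots,n-1$. The only possible outer end inside this disk is the second orbifold point. Since $n-1\ge2$, the disk contains $a$ and $b$. After removing their bigon, what remains is a quadrilateral with sides $a,0,n,b$ and no boundary stop. A formal dissection has no such polygon.
\end{proof}

\begin{remark}
The quadrilateral found in this proof is allowed by (P3). The twins form one doubled arc with a free end, so the quadrilateral lifts to a triangle with the orbifold stop on a side. This is the configuration which the conjecture misses.

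One configuration allowed in \cite{BSW} must also be discarded. In the third non-admissible configuration of \cite[\S8.2]{BSW}, the differential $p_2p_1\mapsto\pm p_n\cdots p_1$ forces the endomorphism $p_n\cdots p_3$ of the loop to have degree $1$. On a nonexceptional disk the group $G$ is trivial, so purity forbids such an endomorphism of an indecomposable summand. In particular, the dissection $\Delta_4$ of \cite[\S8.5]{BSW} does not give a formal generator, contrary to \cite[Theorem 8.6(i)]{BSW}. Our proofs use the results of \cite{BSW} only for standard dissections and their derived invariance, which this does not affect.
\end{remark}

\end{document}
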